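# The Φ⁴ measures in the full subcritical regime: log-Sobolev inequality, uniqueness of the continuum limit, and the Osterwalder–Schrader axioms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Φ⁴ measure with kinetic term $(m^2-\Delta)^s$ in dimension $d\le 3$, for all $s\in(d/4,1)$ and all couplings. We prove a log-Sobolev inequality that is uniform in the lattice spacing and the volume throughout the high-temperature phase. We then show that the lattice measures converge as soon as their susceptibilities converge to a finite positive limit. The limiting measure on $\mathbb R^d$ is non-Gaussian, satisfies all Osterwalder–Schrader axioms, and has a mass gap if $m>0$. For $m=0$ and $2s<d$ we also construct the critical theory. No counterterm is ever computed.

## 1. Introduction

### 1.1 The model

Fix $d\in\{1,2,3\}$, $s\in(d/4,1)$, $m\ge0$ and $\lambda>0$, and put
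$$\varepsilon=2-\frac d{2s}>0 .$$
The condition $\varepsilon>0$ is subcriticality. The number of divergent diagrams tends to infinity as $\varepsilon\downarrow0$.

For $0<a\le1\le L$ with $L/a\in2\mathbb N$, let $\Lambda=a\mathbb Z^d/L\mathbb Z^d$. Integrals, norms, kernels and gradients on $\Lambda$ refer to $a^d$ times counting measure. Let $\Delta$ be the lattice Laplacian and $A=(m^2-\Delta)^s$. For $r\in\mathbb R$ define
$$\nu(d\phi)\propto\exp\Big(-\tfrac12(\phi,A\phi)-\int\big(\tfrac\lambda4\phi^4+\tfrac r2\phi^2\big)\Big)d\phi,\qquad \chi=\chi(r)=\int\langle\phi_0\phi_x\rangle\,dx. \tag{1.1}$$
The bare mass $r$ includes all counterterms, and $\chi$ is the susceptibility. As in [BD], the *high-temperature phase* is the regime in which $\chi$ stays bounded as the cutoffs are removed.

### 1.2 Previous results

- Bailleul, Hoshino and Takano [BHT] proved a transportation inequality, equivalent to a stretched exponential moment, for the invariant measures of a family of Φ⁴ equations covering the full subcritical regime. They expect log-Sobolev inequalities in that regime, and note that their method does not give them.
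- Bauerschmidt and Dagallier [BD] proved the log-Sobolev inequality for $s=1$, $d=2,3$. Their estimates use explicit counterterms of order at most two. For the sine-Gordon model, Radu [Ra] recently covered the full subcritical regime.
- Duch, Gubinelli and Rinaldi [DGR] proved tightness of (1.1), with $m=0$, for all $s>d/4$. Their accumulation points are translation invariant and reflection positive, and have quartic tails. They leave open a characterisation of the limits, rotation invariance, and the full Osterwalder–Schrader (OS) axioms, even at small coupling. See [EW] for the dynamics on the torus.
- Duch and Gubinelli [DG] proved a mass gap for $d=2$, $m=1$, $s>2/3$ and small $\lambda$. They leave $s\in(1/2,2/3]$ open.
- For $s=1$, $d=3$, the OS axioms at small coupling are in [FO, MS, DHYZ]. For small $\varepsilon$, critical renormalisation group flows are constructed in [BMS, Ab].

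### 1.3 Results

Let $C_{\rm LS}$ be the best constant in $\operatorname{Ent}_\nu(\Psi^2)\le2C_{\rm LS}\int\|D\Psi\|_{L^2}^2\,d\nu$.

**Theorem 1.** *There is $C=C(d,s)$ such that, for all $a,L,r,m,\lambda$,*
$$\chi\le C_{\rm LS}\le\chi\exp\Big(C\lambda\big[\chi^\varepsilon+(m^d+L^{-d})\chi^2\big]\Big).\tag{1.2}$$
*This also holds for $s=1$.*

We will see that $r\mapsto\chi(r)$ is a bijection from $\mathbb R$ onto $(0,\infty)$, so $\chi$ can be prescribed on every lattice. Consider a sequence $(a_j,L_j,r_j)$ with $a_j\to0$. Suppose either that $L_j=L$ is constant, and put $X=\mathbb R^d/L\mathbb Z^d$, or that $L_j\to L=\infty$, and put $X=\mathbb R^d$. For $f\in C_c^\infty(X)$ set $\phi(f)=a_j^d\sum_xf(x)\phi_x$.

**Theorem 2.** *Suppose the susceptibilities converge to some $\chi\in(0,\infty)$. Then the measures (1.1) converge, in finite-dimensional distributions and in moments, to a probability measure $\nu_{X,\chi}$ on $\mathcal S'(X)$ with susceptibility $\chi$. The limit does not depend on the sequence $(a_j,L_j,r_j)$. It has the following properties.*

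*(a) It satisfies (1.2) for cylinder functions. It also satisfies Talagrand's inequality: for every probability measure $Q$,*
$$\inf\mathbb E\|\phi-\phi'\|_{L^2(X)}^2\le2C_{\rm LS}\,\mathcal H(Q\,|\,\nu_{X,\chi}),$$
*where the infimum is over couplings of $Q$ and $\nu_{X,\chi}$, and $\mathcal H$ is relative entropy.*

*(b) We have $\log\nu_{X,\chi}(e^{\phi(f)})\le C\|f\|_1(1+\|f\|_\infty)^{1/3}$. In particular the measure is not Gaussian.*

*(c) If $X=\mathbb R^d$, it is invariant under all Euclidean motions, reflection positive and mixing. Its Schwinger functions satisfy all OS axioms [OS].*

*(d) If $X=\mathbb R^d$ and $m>0$, it has a mass gap.*

**Theorem 3.** *Let $m=0$ and $2s<d$. As $\chi\uparrow\infty$, the measures $\nu_{\mathbb R^d,\chi}$ converge to a measure with infinite susceptibility that satisfies (b) and (c).*

Quartic tails as in (b) were obtained by other means in [DGR]. To our knowledge, the other assertions are new in the full subcritical regime.

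The results concern the scalar Gibbs measures (1.1). We do not treat the non-reversible coloured-noise equation on $\mathbb T^4$ that serves as the example in [BHT], nor the low-temperature phase in infinite volume.

### 1.4 Method

For Theorem 1 we estimate the susceptibility by a differential inequality in the mass, in the tradition of [AG]. Counterterms do not appear in it.

For Theorem 2 we remove the long-range couplings of $A$ one scale at a time. This gives a Polchinski flow [Po] that preserves ferromagnetism. Hutchcroft [Hu] uses a similar cutoff for long-range percolation, and the use of correlation inequalities to construct Φ⁴ follows [BFS].

The key estimate is a zero-free region for the partition function that is much larger than the typical field (Section 5). We prove it by a barrier argument inspired by [MSS]. With this estimate, two limits with the same mass agree to all orders at small scales. A large-field bound then shows that they are equal (Section 7).

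## 2. Quoted results

Call a measure $\propto\exp(-\frac12(\phi,K\phi)-\frac\lambda4\int\phi^4)d\phi$ on $\mathbb R^\Lambda$ *ferromagnetic* if $K$ is symmetric with nonpositive off-diagonal entries. Write $U_n$ for its cumulants and $S=U_2$. In the translation-invariant case put $\chi=\int S$ and $B=\int S^2$.

By [SG], such a measure is a limit of ferromagnetic Ising models with $N\to\infty$ spins per site. Here $\phi_x=b\sum_i\sigma_{x,i}$ with $b^{-4}=3\lambda a^dN^3$, and the couplings are $N^{-1}1_{x=y}+O(N^{-3/2})$. A general reference for (C1)–(C3) is [FFS].

**(C1) Griffiths, FKG, GHS.** In a nonnegative external field, monomials have nonnegative expectations and covariances, and third cumulants are nonpositive. Moments therefore increase when entries of $K$ decrease. Increasing functions are positively correlated.

**(C2) Gaussian inequality** [N1]. We have $\langle\phi_x\prod_i\phi_{x_i}\rangle\le\sum_iS(x,x_i)\langle\prod_{l\ne i}\phi_{x_l}\rangle$. Hence $U_4\le0$ and $\log\langle e^{(f,\phi)}\rangle\le\frac12(|f|,S|f|)$. In the translation-invariant case,
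$$(|f|,S|f|)\le\min\big(\chi\|f\|_2^2,\ B^{1/2}\|f\|_1\|f\|_2\big).\tag{2.1}$$

**(C3) Aizenman–Graham inequality** [AG]. For Ising ferromagnets, summing over ordered pairs,
$$|U_4(1,2,3,4)|\le\sum_{u,v}J_{uv}\langle\sigma_1\sigma_2;\sigma_u\sigma_v\rangle S(v,3)S(v,4)+S(1,2)\sum_{v=1,2}S(v,3)S(v,4).$$
Sum this over blocks and use $\langle\sigma_{x,i}\phi_y\rangle=(bN)^{-1}\langle\phi_x\phi_y\rangle$. The couplings $N^{-1}1_{x=y}$ produce the coefficient $b^{-4}N^{-3}=3\lambda a^d$. All other terms are $O(N^{-1/2})$. So in the limit
$$|U_4(x_1,\dots,x_4)|\le3\lambda\int\langle\phi_{x_1}\phi_{x_2};\phi_v^2\rangle S(v,x_3)S(v,x_4)\,dv.\tag{2.2}$$
Since $U_4\le0$, this implies
$$0\le-U_4\le\mathcal T,\qquad\mathcal T(x_1,\dots,x_4):=6\lambda\int\prod_{i=1}^4S(x_i,v)\,dv.\tag{2.3}$$

**(C4) Lee–Yang theorem** [SG]. Put $Z(h)=\langle e^{(h,\phi)}\rangle$ and $F_x(h)=\langle\phi_xe^{(h,\phi)}\rangle/Z(h)$. If $\operatorname{Re}h>0$ everywhere, then $Z(h)\ne0$ and $\operatorname{Re}F_x(h)\ge0$.

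The second assertion follows from the first. For Ising spins, $Z=Z_+e^{h_x}+Z_-e^{-h_x}$, and non-vanishing forces $|Z_-|\le|Z_+|$. Hurwitz's theorem carries this to the limit.

**(C5) Infrared bound** [FILS]. Off the diagonal, $-A$ is a positive mixture of the kernels $(v-\Delta)^{-1}$ with $v>0$, or a nearest-neighbour coupling if $s=1$. So (1.1) is ferromagnetic and reflection positive in planes between sites, and
$$0\le\hat S(k)\le\big(\hat A(k)-\hat A(0)\big)^{-1}\qquad(k\ne0).$$

**(C6) Bauerschmidt–Dagallier criterion** [BD, Section 2], which rests on [DSS]. After the substitution $v=1/t$ it reads
$$C_{\rm LS}\le\int_0^\infty\exp\Big(2\int_v^\infty\big[\chi(r+w)-w^{-1}\big]dw\Big)\frac{dv}{v^2}.$$

## 3. Proof of Theorem 1

Add a mass term $r$ to any translation-invariant ferromagnetic measure. Then
$$-\partial_r\chi=\frac12\iint\langle\phi_0\phi_x;\phi_z^2\rangle\,dx\,dz=\chi^2-\frac12\iint|U_4(0,x,z,z)|\,dx\,dz.$$
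By (2.2), the subtracted term is at most $3\lambda B\,(-\partial_r\chi)$. Hence $y=1/\chi$ satisfies
$$\frac1{1+3\lambda B}\le\partial_ry\le1.\tag{3.1}$$

For (1.1) we have $\hat S\le\chi$ and $\hat A(k)-\hat A(0)\ge(2|k|/\pi)^{2s}-m^{2s}$. Plancherel's identity, (C5) and $4s>d$ give
$$B\le C(m^d+L^{-d})\chi^2+C\int_{\mathbb R^d}\min(\chi,|k|^{-2s})^2dk\le\mathcal B(y),\tag{3.2}$$
where $\mathcal B(y):=C\big[y^{-\varepsilon}+(m^d+L^{-d})y^{-2}\big]$. By (3.1) and (3.2), $r\mapsto y$ is an increasing bijection from $\mathbb R$ onto $(0,\infty)$.

Write $y(v)=1/\chi(r+v)$ and $I(y)=3\lambda\int_y^\infty\mathcal B(z)\,dz/z$. Since $dv\le(1+3\lambda\mathcal B(y))\,dy$,
$$\int_v^V\frac{dw}{y(w)}\le\log\frac{y(V)}{y(v)}+I(y(v)).$$
Also $y(V)\le y(0)+V$. So the inner integral in (C6) is at most $\log(v/y(v))+I(y(v))$, and
$$C_{\rm LS}\le\int_0^\infty\frac{e^{2I(y(v))}}{y(v)^2}dv\le\int_{1/\chi}^\infty\frac{e^{2I(y)}}{y^2}\big(1+6\lambda\mathcal B(y)\big)dy=\chi e^{2I(1/\chi)}.$$
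This is the upper bound in (1.2). The lower bound is the Poincaré inequality applied to $\int\phi$. ∎

## 4. A ferromagnetic flow

### 4.1 Definition

From now on $s<1$. For $u>0$ set
$$\ell_u=u^{-1/(2s)},\qquad\tau_u=\Gamma(1-s)^{-1/s}\ell_u^2,\qquad P_u=e^{-\tau_u(m^2-\Delta)},\qquad R_\mu=\int_0^\mu P_u\,du .$$
Subordination gives $A=\int_0^\infty(1-P_u)\,du$. The kernel $P_u$ is nonnegative and positive definite, and
$$p_u:=\int P_u\le1,\qquad\int_0^\infty(1-p_u)\,du=m^{2s},\qquad\|P_u\|_\infty=P_u(0)\le C(1+u)^{2-\varepsilon}.\tag{4.1}$$

For $\mu\ge0$ define $\nu_\mu\propto e^{-(\phi,R_\mu\phi)/2}\nu$. Its quadratic form is
$$K_\mu=\mu+r+\int_\mu^\infty(1-P_u)\,du,$$
so $\nu_\mu$ is ferromagnetic. Quantities attached to $\nu_\mu$ carry the index $\mu$, which we sometimes omit. In particular $y_\mu=1/\chi_\mu$.

On a fixed lattice, as $\mu\to\infty$, rescale $\phi$ by $\mu^{-1/2}$ and expand the quartic term. This gives
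$$K_\mu=\mu+r+O(\mu^{1-1/s}),\qquad S_\mu=K_\mu^{-1}+O(\mu^{-3}),\qquad\mu^4\int U_{4,\mu}(0,\cdot)\to-6\lambda.\tag{4.2}$$
These asymptotics serve only as boundary conditions, so they need not be uniform in the lattice.

If an even measure is tilted by $e^{\vartheta(\phi,K\phi)/2}$, the derivative of $U_n$ at $\vartheta=0$ is
$$\mathcal F_n^K(x)=\frac12\iint K(z,z')\Big[U_{n+2}(x,z,z')+\sum_{I}U_{|I|+1}(x_I,z)\,U_{n-|I|+1}(x_{I^c},z')\Big]dz\,dz'.\tag{4.3}$$
Here $n$ is even and $I\subset\{1,\dots,n\}$ has odd size. Thus $-\partial_\mu U_n=\mathcal F_n^{P_\mu}$. For $n=2$ this reads
$$-\partial_\mu S=S*P*S-E,\qquad\partial_\mu y=p-y^2\int E,\tag{4.4}$$
where $E(x)=-\frac12\iint P(z-z')U_4(0,x,z,z')\,dz\,dz'$. By (2.3),
$$0\le E\le3\lambda P(0)\chi^2\,S*S.\tag{4.5}$$

For a symmetric multilinear form $U$, define
$$\|U\|=\sup\big\{|U(h_1,\dots,h_n)|:\ \|h_1\|_1\le1,\ \|h_2\|_\infty,\dots,\|h_n\|_\infty\le1\big\},$$
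where the $h_i$ are complex test functions. For a translation-invariant two-point kernel this is the total variation norm.

Let $K(z,z')=g(z)P(z-z')g(z')$ with $0\le g\le1$. We will use two bounds on the terms of (4.3):
$$\text{first term}\le\tfrac12P(0)\|U_{n+2}\|,\qquad\text{term }I\le\tfrac12\|U_{|I|+1}\|\,\|U_{n-|I|+1}\|.\tag{4.6}$$
For the first, write $P$ as a positive mixture of plane waves. For the second, the factor containing $h_1$ is a finite measure in its last variable, the other factor is a bounded function, and $K$ is a contraction on $L^\infty$. Both bounds hold for arbitrary symmetric forms in place of the cumulants.

### 4.2 The two-point function

Let $Y=Y(d,s,m,\lambda)\ge1$ be a large constant, fixed in the next proof. In the rest of Section 4 and in Section 5 we assume
$$\chi(r)\ge1/N,\qquad\chi(r+N)\le1/Y.\tag{4.7}$$
The constants $c$, $C$ and $\mu_0\ge1$ may depend on $d,s,m,\lambda,N$, but not on $a,L,r$. By (3.1) and (3.2), condition (4.7) holds whenever
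$$N\ge1/\chi\qquad\text{and}\qquad N\ge\int_{1/\chi}^Y\big(1+3\lambda\mathcal B(y)\big)dy.\tag{4.8}$$
So a single $N$ works for all $\chi$ in a compact subset of $(0,\infty)$. Put $\delta=\min(\varepsilon,\frac12)$.

**Lemma 4.1.** *For $u\ge\mu\ge\mu_0$,*
$$|\mu\chi_\mu-1|\le C\mu^{-\delta},\qquad\exp\int_\mu^u\chi_v\,dv\le C\frac u\mu,\qquad B_\mu\le C\mu^{-\varepsilon}.$$

*Proof.* By (4.1), (4.4) and (4.5),
$$1\ge\partial_\mu y\ge p_\mu-C_1(1+\mu)^{2-\varepsilon}y^{-2},\qquad C_1=C_1(d,s,\lambda).$$
Suppose first that $y_0\ge Y$. As long as $y_u\ge(Y+u)/2$ on $[0,\mu]$, we have
$$y_\mu\ge Y+\mu-m^{2s}-4C_1\int_0^\mu(Y+u)^{-\varepsilon}du.$$
For $Y$ large, the right side is at least $\frac34(Y+\mu)$. By continuity the bound holds for all $\mu$. Hence $y_\mu\ge\mu-C\mu^{1-\delta}$ for $\mu\ge1$.

In general, apply this at mass $r+N$ and use $y_\mu(r)\ge y_\mu(r+N)-N$, from (3.1). Together with $y_\mu\le N+\mu$, this gives the first two claims.

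Finally, (4.4) gives $S_\mu\le\int_\mu^\infty S_u*P_u*S_u\,du$. So $\|S_\mu\|_2\le\int_\mu^\infty\chi_u^2P_u(0)^{1/2}du\le C\mu^{-\varepsilon/2}$. ∎

Below, $|x|$ denotes distance to the origin on the torus.

**Lemma 4.2.** *(a) If $\mu\ge\mu_0$ and $a\le\ell_\mu$, then $\int e^{c|x|/\ell_\mu}S_\mu\le C/\mu$.*

*(b) We have $\int|x|^sS_0\le C$. If $m>0$, then also $\int e^{c|x|}S_0\le C$. In (b) the constants depend in addition on an upper bound for $\chi$.*

*Proof.* Let $\kappa\le1/a$ and $\omega(x)=\cosh(\kappa|x^i|)$, where $x^i$ is one coordinate. Since $\omega(x+x')+\omega(x-x')\le2\omega(x)\omega(x')$, the functional $f\mapsto\int\omega f$ is submultiplicative under convolution of even nonnegative kernels. The exponential moment of the random walk gives $\int\omega P_u\le p_ue^{2\kappa^2\tau_u}$. So by (4.4), the quantity $\Xi_u=\int(\omega-1)S_u$ satisfies
$$-\Xi_u'\le(2\chi_u+\Xi_u)\Xi_u+(\chi_u+\Xi_u)^2p_u\big(e^{2\kappa^2\tau_u}-1\big).\tag{4.9}$$

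Put $\eta=\frac12\min(1,1/s-1)$. By (4.2), $\Xi_v=O(v^{-2-2\eta})$ as $v\to\infty$. Let $\kappa\le c/\ell_\mu$ with $c\le 1$, let $u\ge\mu$, and suppose $\Xi_v\le\eta/v$ for all $v\ge u$. Gronwall's lemma from infinity gives
$$\Xi_u\le C\kappa^2\int_u^\infty(v/u)^{2+\eta}v^{-2-1/s}dv\le C\kappa^2\ell_u^2/u.\tag{4.10}$$
For small $c$ this is at most $\eta/(2u)$. By continuity, (4.10) holds for all $u\ge\mu$. Summing over coordinates and reducing $c$ proves (a).

For (b), $J_u=\int|x|^sS_u$ satisfies $-J_u'\le2\chi J_u+C\chi^2u^{-1/2}$, and $J_{\mu_0}\le C$ by (4.10). Hence $J_0\le C$.

If $m>0$ and $\kappa\le m/2$, then $p_u(e^{2\kappa^2\tau_u}-1)\le C\kappa^2$ for all $u$. Also $\Xi_{\mu_0}\le C\kappa^2$ for small $\kappa$. Integrating (4.9) over $[0,\mu_0]$ then gives $\Xi_0\le1$ for small $\kappa$. ∎

**Lemma 4.3.** *Let $\langle\cdot\rangle'$ be ferromagnetic with two-point function at most $S_0$. Let $K$ be symmetric with $0\le K(z,z')\le\bar K(z-z')$. For fixed test functions $f_1,\dots,f_n$,*
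$$\Big|\iint K(z,z')\Big\langle\prod_i\phi(f_i);\phi_z\phi_{z'}\Big\rangle'dz\,dz'\Big|\le C_f\|\bar K\|_1 .$$
*If $K$ vanishes for $|z|,|z'|\le\rho$, the bound improves to $C_f\|\bar K\|_1\rho^{-s}$. The constants depend on $\chi$ as in Lemma 4.2(b).*

*Proof.* By (C1) we may replace $f_i$ by $|f_i|$. Apply (C2) at $z$ and then at $z'$. This bounds the covariance by $C_f\sum_{i\ne l}(S_0*|f_i|)(z)\,(S_0*|f_l|)(z')$. Each factor is bounded in $L^1\cap L^\infty$. By Lemma 4.2(b), its integral over $|z|>\rho$ is at most $C_f\rho^{-s}$. ∎

## 5. A large zero-free region

Use the notation of (C4). Identify numbers with constant fields, and set $M(t)=-iF_0(it)$.

**Lemma 5.1.** *Consider a translation-invariant ferromagnetic measure, and suppose $Z(it)\ne0$ for $0\le t\le T$.*

*(a) For $0\le t\le T$ we have $M(t)=\sum_{l\ge1}a_lt^{2l-1}$ with all $a_l\ge0$. Moreover $a_1=\chi$ and $a_2=-\frac16\int U_4(0,\cdot)\le\lambda\chi^4$.*

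*(b) For every complex field $h$ with $\|h\|_\infty\le T$, we have $Z(h)\ne0$ and $|F_x(h)|\le M(T)$.*

*Proof.* (a) On constant fields, $Z$ is even and entire of order at most $4/3$. By (C4) its zeros have the form $\pm i\alpha_k$, with $0<\alpha_1\le\alpha_2\le\cdots$. Hadamard's theorem gives $Z(z)=\prod_k(1+z^2/\alpha_k^2)$, so
$$M(t)=L^{-d}\sum_k\frac{2t}{\alpha_k^2-t^2}.\tag{5.1}$$
Together with (2.3), this proves (a).

(b) For a complex field $w$ with $\|w\|_\infty<1$ and a number $|z|\le1$, put
$$w_x^z=\frac{w_x+z}{1+w_xz}.$$
If $|z|=1$, then $\operatorname{Im}w_x^z=(1-|w_x|^2)\operatorname{Im}z/|1+w_xz|^2$. Also $w^{\pm1}=\pm1$. By (C4) and evenness, $z\mapsto Z(iTw^z)$ has no zero on the unit circle. Its number of zeros in the disc is therefore independent of $w$. For $w=0$ there are none. Taking $z=0$ gives $Z(iTw)\ne0$.

Now $\varphi(z)=-iF_x(iTw^z)$ is holomorphic on the closed disc, and $\varphi(\pm1)=\pm M(T)$. So
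$$\psi(z)=\frac{M(T)}2-\frac{z\,(\varphi(z)-M(T)z)}{1-z^2}$$
is holomorphic there too. On the circle, $\operatorname{Re}\psi=\operatorname{Im}\varphi/(2\operatorname{Im}z)$, which is nonnegative by (C4). Carathéodory's inequality gives
$$|\varphi(0)|=|\psi'(0)|\le2\psi(0)=M(T).$$
This proves (b) for $\|h\|_\infty<T$. Applying it with $T'\downarrow T$ covers the boundary. ∎

**Proposition 5.2.** *Put $\gamma=(100\lambda)^{-1/2}$ and $T_\mu=\gamma\mu^{3/2}$. After increasing $\mu_0$, for all $\mu\ge\mu_0$ and all complex $h$ with $\|h\|_\infty\le T_\mu$,*
$$Z_\mu(h)\ne0,\qquad|F_{x,\mu}(h)|\le\tfrac{11}{10}\gamma\mu^{1/2}.$$

*Proof.* Let $q(\mu)=M_\mu(T_\mu)/(\gamma\mu^{1/2})$. By Lemma 5.1, it suffices to show
$$\alpha_1(\mu)>T_\mu\qquad\text{and}\qquad q(\mu)<\tfrac{11}{10}.\tag{5.2}$$

*Step 1: on a fixed lattice, (5.2) holds for all large $\mu$.* Write $K_\mu1=k_\mu1$, so that $k_\mu=\mu+O(1)$. For each $t\in[0,T_\mu]$ there is $b\in[0,\frac{21}{20}\gamma\mu^{1/2}]$ with $t=k_\mu b-\lambda b^3$. Shift the contour by $\phi=\xi+ib$. The linear terms cancel, and $Z_\mu(it)$ becomes a positive multiple of
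$$\int\exp\Big(-\tfrac12\big(\xi,(K_\mu-3\lambda b^2)\xi\big)-\tfrac\lambda4\int\xi^4\Big)\,e^{-i\lambda b\int\xi^3}\,d\xi.$$
Since $3\lambda b^2\le\mu/10$, the positive weight makes $\xi=O(\mu^{-1/2})$ in all moments. The phase is then $O(1/\mu)$, uniformly in $t$. Hence $Z_\mu(it)\ne0$ and $M_\mu(t)=b+O(\mu^{-1/2})$.

*Step 2: a differential inequality.* Let $\zeta$ be a centred Gaussian field with covariance $P_\mu$. Differentiating in $\mu$ gives
$$-\partial_\mu F_0=\tfrac12\mathbb E\,D^2F_0[\zeta,\zeta]+DF_0[P_\mu F].\tag{5.3}$$
Put $f(w)=-iF_0(iw)$, which is real for real $w$. At the constant field $w=t\in(0,\alpha_1)$, equation (5.3) reads
$$-\partial_\mu M=-\tfrac12\mathbb E\,D^2f[\zeta,\zeta]+p_\mu M\,\partial_tM.$$
By Lemma 5.1(b), the function $\vartheta\mapsto\operatorname{Re}f(te^{i\vartheta\zeta})$ is maximal at $\vartheta=0$. Its second derivative there gives $t^2D^2f[\zeta,\zeta]+t\,Df[\zeta^2]\ge0$. Since $\mathbb E\zeta_x^2=P_\mu(0)$, we obtain
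$$-\partial_\mu M\le\Big(M+\frac{P_\mu(0)}{2t}\Big)\partial_tM.\tag{5.4}$$

*Step 3: the barrier.* Where $\alpha_1(\mu)>T_\mu$, inequality (5.4) gives
$$\mu q'\ge-\frac q2+\Big(\frac32-q-\frac{P_\mu(0)}{2\gamma^2\mu^2}\Big)\,\mu\,\partial_tM(T_\mu).$$
Lemma 5.1(a) gives $\partial_tM\ge5M/t-4a_1-2a_2t^2$. Hence
$$\mu\,\partial_tM(T_\mu)\ge5q-4\mu\chi_\mu-\tfrac1{50}(\mu\chi_\mu)^4.$$
So at any point where $q=1.1$, Lemma 4.1 and (4.1) give
$$\mu q'\ge-0.55+0.4\cdot1.48-C\mu^{-\delta}>0,$$
provided $\mu\ge\mu_0$ with $\mu_0$ large.

Let $\mu_*$ be the infimum of the numbers above which (5.2) holds. It is finite by Step 1. Suppose $\mu_*\ge\mu_0$. By (5.1) and the bound on $q$, the gap $\alpha_1(\mu)-T_\mu$ stays bounded away from zero as $\mu\downarrow\mu_*$. By Hurwitz's theorem it is positive near $\mu_*$. So $q(\mu_*)=1.1$, and then $q'(\mu_*)>0$. This contradicts $q<1.1$ on $(\mu_*,\infty)$. ∎

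**Corollary 5.3.** *For $\mu\ge\mu_0$ and all $n$,*
$$\|U_{n,\mu}\|\le n!\,C^n\mu^{2-3n/2},\qquad\|U_{4,\mu}+\mathcal T_\mu\|\le C\mu^{-4-\varepsilon}.\tag{5.5}$$

*Proof.* The first bound is Cauchy's estimate for $F_x(\sum_{i=2}^nz_ih_i)$ on $|z_i|\le T_\mu/(n-1)$.

For the second, let $G=-\int U_4(0,\cdot)$. By (4.3) and (4.6),
$$-\partial_\mu G=4p\chi G+O\big(P(0)\|U_6\|\big).$$
Combining this with (4.4) gives
$$|\partial_\mu(Gy^4)|\le Cy^4P(0)\|U_6\|+4Gy^5\int E\le C\mu^{-1-\varepsilon}.$$
By (4.2), $Gy^4\to6\lambda$. So the nonnegative kernel $U_4+\mathcal T$ has mass $6\lambda\chi^4-G\le C\mu^{-4-\varepsilon}$. ∎

**Corollary 5.4.** *We have $\log\nu(e^{(f,\phi)})\le C\|f\|_1(1+\|f\|_\infty)^{1/3}$, with $C=C(d,s,m,\lambda,N)$.*

*Proof.* Let $\mathsf m_\mu(h)=F_{0,\mu}(h)$ for constant $h\ge0$. Take $h=\sigma T_\mu$ with $\sigma$ small and fixed. The previous proof shows $a_2=\lambda\mu^{-4}(1+O(\mu^{-\delta}))$. So Lemma 5.1(a) and (5.2) give, for large $\mu$,
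$$\frac{\mu\,\mathsf m_\mu(h)}h\le1+C\mu^{-\delta}-\frac{\sigma^2}{100}+\frac{11}{10}\sigma^4\le1-c.$$

By (5.3) and the GHS inequality, $-\partial_u\mathsf m_u\le\mathsf m_u\,\partial_h\mathsf m_u$. Put $k=(1-c)h/\mu$ and $e(u)=\mathsf m_u(h-k(\mu-u))-k$. Then $e'\ge-e\,\partial_h\mathsf m_u$ and $e(\mu)\le0$, so $e(0)\le0$.

This says that $\mathsf m_0(c\sigma\gamma\mu^{3/2})\le\sigma\gamma\mu^{1/2}$ for all large $\mu$. Hence $\mathsf m_0(h)\le C(1+h)^{1/3}$ for all $h\ge0$. By (C1), $\log\nu(e^{(f,\phi)})\le\|f\|_1\,\mathsf m_0(\|f\|_\infty)$. ∎

## 6. Continuum trajectories

On $X$, define $P_u$ and $R_\mu$ with the continuum Laplacian. If $X=\mathbb R^d$, fix a radial $g_1\in C_c^\infty$ with $0\le g_1\le1$ and $g_1=1$ on the unit ball, and put $g_\rho=g_1(\cdot/\rho)$. If $X$ is a torus, put $g_\rho=1$.

**Definition.** A *trajectory* consists of even, translation-invariant probability measures $\nu$ and $(\nu_\mu)_{\mu\ge\mu_0}$ on $\mathcal S'(X)$. The moments of $\nu_\mu$ are required to be locally finite measures that depend vaguely continuously on $\mu$. The following must hold for some constants.

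**(T1)** Against test functions, $U_{n,\mu}-U_{n,V}=\lim_{\rho\to\infty}\int_\mu^V\mathcal F_{n,u}^{g_\rho P_ug_\rho}\,du$.

**(T2)** We have $S_\mu\ge0$, $\ |\mu\chi_\mu-1|\le C\mu^{-\delta}$ and $\int e^{c|x|/\ell_\mu}S_\mu\le C/\mu$. The bounds (2.3) and (5.5) hold.

**(T3)** With $g=g_\rho$ and $\rho=\mu^{2/s}$, the measure $e^{(g\phi,R_\mu g\phi)/2}\nu_\mu$ is finite. Its normalisation $\tilde\nu_\mu$ satisfies, for all test functions $f$,
$$\tilde\nu_\mu(e^{\phi(f)})\le e^{C\|f\|_1\|f\|_2},\qquad\lim_{\mu\to\infty}\tilde\nu_\mu(e^{\phi(f)})=\nu(e^{\phi(f)}).$$

On $\mathbb R^d$, this definition is invariant under $O(d)$.

**Proposition 6.1.** *Under the hypothesis of Theorem 2, the lattice measures $\nu^j$ and $(\nu^j_\mu)_{\mu\ge\mu_0}$ converge along a subsequence to a trajectory. Their susceptibilities converge to those of the limits.*

*Proof.* The moment measures are positive, and locally bounded uniformly in $j$, by (C1) and (C2). By Lemma 4.3, tested moments are uniformly Lipschitz in $\mu$. So along a subsequence all moments converge vaguely, for all $\mu\ge0$.

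By (C2) and (2.1), the finite-dimensional distributions converge too, and the limiting characteristic functionals are $L^2$-continuous. Minlos' theorem gives the limiting measures. They are translation invariant because $a_j\to0$.

By Lemma 4.2(b), the kernels $S^j_\mu\le S_0^j$ are tight. So the susceptibilities and the kernels $\mathcal T_\mu^j$ converge. Property (T2) now follows from Lemmas 4.1 and 4.2 and Corollary 5.3.

*Proof of (T1).* On the lattice, split $\mathcal F^{P}=\mathcal F^{g_\rho Pg_\rho}+\mathcal F^{P-g_\rho Pg_\rho}$. Cumulants are polynomials in moments, so Lemma 4.3 bounds the second term by $C\rho^{-s}$, uniformly in $j$ and $u$. The first term converges boundedly as $j\to\infty$, because lattice heat kernels converge locally uniformly.

*Proof of (T3).* Define $Q^j=\frac12(g\phi,R_\mu^j g\phi)$ and $\tilde\nu^j_\mu\propto e^{Q^j}\nu^j_\mu$ on the lattice. The quadratic forms
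$$A+r+\vartheta(R_\mu-gR_\mu g),\qquad0\le\vartheta\le1,$$
interpolate between $\nu^j$ and $\tilde\nu^j_\mu$. They are ferromagnetic, and by (C1) their two-point functions are at most $S^j_0$. So (C2), (2.1) and (3.2) give the exponential bound in (T3). By Lemma 4.3, each tested moment of $\tilde\nu_\mu^j$ differs from that of $\nu^j$ by at most $C_f\mu\rho^{-s}=C_f/\mu$.

It remains to identify an arbitrary subsequential limit $\tilde\nu$ of $\tilde\nu_\mu^j$. For kernels $K$ supported in a fixed compact set, positivity of the four-point function gives
$$\tilde\nu_\mu^j\big((\phi,K\phi)^2\big)\le C\|K\|_\infty^2.$$
Approximate $gR_\mu g$ in $C_c^\infty$ by finite sums of tensor products. It follows that $(\phi(f),Q^j)$ converges in law to $(\phi(f),Q)$ under $\tilde\nu$, where $Q=\frac12(g\phi,R_\mu g\phi)$. Since $Q^j\ge0$, the identity $\nu^j_\mu\propto e^{-Q^j}\tilde\nu_\mu^j$ passes to the limit. Hence $\tilde\nu\propto e^Q\nu_\mu$. ∎

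## 7. A trajectory is determined by one number

**Theorem 7.1.** *For any two trajectories on $X$ with the same $s,m,\lambda$, the limit*
$$\theta=\lim_{\mu\to\infty}\big(1/\chi_\mu-1/\chi_\mu'\big)$$
*exists and is finite. If $\theta=0$, then $\nu=\nu'$.*

In this section a prime marks the second trajectory, and a bar marks a difference, as in $\bar U_n=U_n-U_n'$. We write $f_\mu\prec\mu^b$ if $|f_\mu|\le C_\eta\mu^{b+\eta}$ for every $\eta>0$ and all $\mu\ge\mu_0$.

### 7.1 Agreement to all orders

For $\beta\ge0$, consider the statement
$$H(\beta):\qquad\|\bar U_{n,\mu}\|\prec\mu^{2-3n/2-\beta}\quad\text{for every even }n\ge4.$$
By (5.5), $H(0)$ holds. Assume $H(\beta)$ and put $\beta_1=\beta+\varepsilon$. We prove two things.

- If $\beta_1>1$, then $\theta$ exists.
- If $\beta_1\le1$, or if $\theta=0$, then $\|\bar S\|\prec\mu^{-1-\beta_1}$ and $H(\beta_1)$ holds.

For $n=2$, the cutoff in (T1) can be removed by dominated convergence, using (2.3). So (4.4) and (4.5) hold, with derivatives understood almost everywhere. By (4.6),
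$$\|\bar E\|\le\tfrac12P(0)\|\bar U_4\|\prec\mu^{-2-\beta_1}.$$
By (T2) and (4.5), the kernels $\bar E$ and $P*\bar S$ have bounded exponential moments on the scale $\ell_\mu$. The region $|x|>\mu^\eta\ell_\mu$ therefore contributes less than any negative power of $\mu$ to each of their moments. In particular,
$$\int|x|^2|\bar E|\prec\ell_\mu^2\,\mu^{-2-\beta_1}.\tag{7.1}$$

*Step 1: zero momentum.* By (4.4),
$$|\partial_\mu\bar y|\le C\mu^{-1-\varepsilon}|\bar y|+C\mu^2\|\bar E\|.$$
If $\beta_1\le1$, Gronwall's lemma from $\mu_0$ gives $\bar y\prec\mu^{1-\beta_1}$. If $\beta_1>1$, it shows that $\bar y$ is bounded with integrable derivative, so $\theta$ exists. If moreover $\theta=0$, Gronwall's lemma from infinity gives $\bar y\prec\mu^{1-\beta_1}$ again.

So in both cases under consideration, $\bar\chi=-\chi\chi'\bar y\prec\mu^{-1-\beta_1}$.

*Step 2: nonzero momentum.* Let $D(k)=\hat{\bar S}(k)-\bar\chi$ and $b(k)=\hat P(k)\big(\hat S(k)+\hat S'(k)\big)$. By (4.4),
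$$-\partial_\mu D=b(k)D+\big(b(k)-b(0)\big)\bar\chi-\big(\hat{\bar E}(k)-\hat{\bar E}(0)\big).$$
All kernels here are even, so (T2) gives
$$|b(k)|\le\chi+\chi',\qquad|b(k)-b(0)|+|D(k)|\le C|k|^2\ell_\mu^2/\mu.$$
Since $s<1$, it follows that $V^2D_V(k)\to0$ as $V\to\infty$. Gronwall's lemma from infinity, with (7.1) and Step 1, gives for small $\eta$
$$|D_\mu(k)|\le C_\eta|k|^2\int_\mu^\infty(u/\mu)^2u^{-2-\beta_1-1/s+\eta}du\le C_\eta|k|^2\ell_\mu^2\,\mu^{-1-\beta_1+\eta}.$$

Fourier inversion now gives $\|P*\bar S\|_\infty\prec\ell_\mu^{-d}\mu^{-1-\beta_1}$. Splitting at $|x|=\mu^\eta\ell_\mu$ gives $\|P*\bar S\|_1\prec\mu^{-1-\beta_1}$. Finally,
$$\bar S_\mu=\int_\mu^\infty\big[(S+S')*P*\bar S-\bar E\big]du,$$
so $\|\bar S_\mu\|\prec\mu^{-1-\beta_1}$.

*Step 3: higher cumulants.* We use induction on even $n\ge4$. Subtract the two equations (T1) and apply (4.6). There are three kinds of terms.

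- The terms containing $\bar U_n$ contribute at most $n\chi_u\|\bar U_n\|$.
- The term containing $\bar U_{n+2}$ is $\prec u^{2-\varepsilon}u^{-1-3n/2-\beta}=u^{1-3n/2-\beta_1}$, by $H(\beta)$.
- Each remaining term is the product of some $\bar U_l$ with $l<n$ and a cumulant of order $n+2-l$. It obeys the same bound, by Step 2, the induction hypothesis and (5.5).

Gronwall's lemma gives
$$\|\bar U_{n,\mu}\|\le C_n(V/\mu)^n\|\bar U_{n,V}\|+C_{n,\eta}\int_\mu^V(u/\mu)^nu^{1-3n/2-\beta_1+\eta}du.$$
The first term tends to zero as $V\to\infty$. For $n\ge6$ this follows from (5.5). For $n=4$ it follows from
$$\|\bar U_{4,V}\|\le\|\mathcal T_V-\mathcal T_V'\|+CV^{-4-\varepsilon}\le CV^{-3}\|\bar S_V\|+CV^{-4-\varepsilon}=o(V^{-4}).$$
For $\eta<\beta_1$, the integral converges as $V\to\infty$, because $n\ge4$. It is $O(\mu^{2-3n/2-\beta_1+\eta})$. This proves $H(\beta_1)$.

Iterating from $\beta=0$ shows that $\theta$ exists. If $\theta=0$, the iteration continues indefinitely and yields
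$$\|\bar U_{n,\mu}\|=O(\mu^{-b})\qquad\text{for every }n\text{ and every }b.\tag{7.2}$$

### 7.2 Exact agreement

Assume $\theta=0$. Let $g$ be as in (T3), and put
$$H_\mu=\mu^{3/2-\varepsilon/8},\qquad W_\mu(h)=\log\nu_\mu(e^{\phi(h)}).$$
The volume of $\operatorname{supp}g$ is at most $C\mu^{2d/s}$.

*Small fields.* Let $h$ be a test function supported in $\operatorname{supp}g$, with $\|h\|_\infty\le2H_\mu$. For large $\mu$, (5.5) shows that $W_\mu(h)$ is the sum of its cumulant series. Therefore
$$|W_\mu(h)-W_\mu'(h)|\le C\mu^{2d/s}\sum_n\frac{\|\bar U_{n,\mu}\|(2H_\mu)^n}{n!}=:e_\mu.$$
By (5.5), the $n$-th summand is at most $2\mu^2(2C\mu^{-\varepsilon/8})^n$. So for a large fixed $n_0$, the terms $n>n_0$ contribute $o(1)$ to $e_\mu$. The terms $n\le n_0$ do so by (7.2). Hence $e_\mu\to0$.

*Large fields.* Let $\mathcal N$ be the law of the smooth centred Gaussian field with covariance $R_\mu$. Define
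$$\mathbf P(d\phi,d\zeta)\propto e^{\phi(g\zeta)}\,\nu_\mu(d\phi)\,\mathcal N(d\zeta).$$
Under $\mathbf P$, the field $\phi$ has law $\tilde\nu_\mu$. By the Cameron–Martin formula, $\zeta=\zeta^0+R_\mu(g\phi)$, where $\zeta^0$ has law $\mathcal N$.

By (4.1),
$$\|R_\mu\|_1\le\mu,\qquad R_\mu(0)\le C\mu^{3-\varepsilon},\qquad\|R_\mu\|_2\le C\mu^{2-\varepsilon/2}.$$
So (T3) shows that each $\zeta(x)$ is sub-Gaussian with variance parameter $C\mu^{3-\varepsilon/2}$. In the same way, $\nabla\zeta(x)$ is sub-Gaussian with parameter $C\mu^C$.

Apply the Gagliardo–Nirenberg inequality $\|h\|_\infty\le C_q\|h\|_q^{1-d/q}\|h\|_{W^{1,q}}^{d/q}$ to $h=g\zeta$. For every $q>d$,
$$\mathbf E\|g\zeta\|_\infty\le C_q\,\mu^{3/2-\varepsilon/4+C/q}.$$
Taking $q$ large, we see that the event $\mathcal G=\{\|g\zeta\|_\infty\le H_\mu\}$ satisfies $\mathbf P(\mathcal G)\to1$.

*Conclusion.* Fix a test function $f$. By (T3), $\mathbf Ee^{2\phi(f)}$ is bounded in $\mu$. So
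$$\nu(e^{\phi(f)})=\lim_{\mu\to\infty}\mathbf E\big[e^{\phi(f)}\,\big|\,\mathcal G\big]=\lim_{\mu\to\infty}\frac{\int_{\mathcal G}e^{W_\mu(g\zeta+f)}\mathcal N(d\zeta)}{\int_{\mathcal G}e^{W_\mu(g\zeta)}\mathcal N(d\zeta)}.$$
The same formula holds for $\nu'$ with $W'_\mu$ in place of $W_\mu$. For large $\mu$, the two ratios differ by a factor in $[e^{-2e_\mu},e^{2e_\mu}]$. Hence $\nu=\nu'$, which proves Theorem 7.1. ∎

## 8. Proofs of Theorems 2 and 3

**Convergence.** Take two lattice sequences with the same $X$ and $\chi$. By Proposition 6.1, extract trajectories $(\nu,\nu_\mu)$ and $(\nu',\nu_\mu')$. By symmetry we may assume $\theta\ge0$.

Increase every bare mass of the second sequence by $\theta$. By (3.1), the new susceptibilities stay in a compact subset of $(0,\infty)$. Along a further subsequence we obtain a third trajectory $(\nu'',\nu_\mu'')$. By (3.1), (3.2) and the bound on $B_\mu$ in Lemma 4.1,
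$$\frac\theta{1+C\mu^{-\varepsilon}}\le\frac1{\chi''_\mu}-\frac1{\chi_\mu'}\le\theta,\qquad\qquad\frac1{\chi''}-\frac1\chi\ge\frac\theta{1+C}.$$
The first estimate gives $1/\chi_\mu-1/\chi''_\mu\to0$. By Theorem 7.1, $\nu''=\nu$, and so $\chi''=\chi$. The second estimate then forces $\theta=0$, and hence $\nu'=\nu$.

Thus all subsequential limits of all admissible sequences coincide.

**Proof of (a).** The log-Sobolev inequality passes to the limit for bounded $C^1$ cylinder functions with bounded derivatives. The lower bound follows from the Poincaré inequality for $\phi(g_\rho)$ as $\rho\to\infty$.

Choose an orthonormal basis $(e_i)$ of $L^2(X)$ consisting of test functions and spanning a dense subspace of $C_c^\infty(X)$. The law of $(\phi(e_i))_{i\le n}$ satisfies the log-Sobolev inequality with constant $C_{\rm LS}$. By [OV, Go], it satisfies Talagrand's inequality with constant $2C_{\rm LS}$.

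Relative entropy decreases under projection. Take a weak limit of the optimal couplings in $\mathbb R^{\mathbb N}\times\mathbb R^{\mathbb N}$. Lower semicontinuity of the $\ell^2$ distance gives the claim.

**Proof of (b).** The bound is the limit of Corollary 5.4. Since $\chi>0$, some $\phi(f)$ has positive variance. Its log-Laplace transform grows at most like $|t|^{4/3}$, so it is not Gaussian.

**Proof of (c).** The image of a trajectory under an element of $O(d)$ is a trajectory with the same $\chi_\mu$. By Theorem 7.1, $\nu_{\mathbb R^d,\chi}$ is therefore $O(d)$-invariant. Translation invariance was shown in Proposition 6.1. Reflection positivity passes to the limit from (C5). The OS growth condition follows from (C2) and (2.1).

For mixing we use an argument of Newman [N2]. On the lattice, the functions $\phi(|f|)\pm\cos\phi(f)$ and $\phi(|f|)\pm\sin\phi(f)$ are increasing. The FKG inequality therefore gives
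$$\big|\operatorname{Cov}(e^{i\phi(f)},e^{i\phi(f')})\big|\le4\,(|f|,S|f'|),\tag{8.1}$$
and this passes to the limit. Since $S$ is a finite measure, the right side tends to zero when $f'$ is translated to infinity. So the measure is mixing. As all moments are finite, the Schwinger functions cluster.

**Proof of (d).** By Lemma 4.2(b), the right side of (8.1) is at most
$$C\|f\|_1\|f'\|_\infty\,e^{-c\,\operatorname{dist}(\operatorname{supp}f,\,\operatorname{supp}f')}.$$
The vectors $e^{i\phi(f)}$, with $f$ supported at positive times, span a dense subspace of the OS Hilbert space. By the spectral theorem, the Hamiltonian has a unique vacuum and its spectrum lies in $\{0\}\cup[c,\infty)$. ∎

**Proof of Theorem 3.** By (C1), the moment measures of $\nu_{\mathbb R^d,\chi}$ increase with $\chi$. By (C5), $\hat S(k)\le|k|^{-2s}$, and this function is locally integrable because $2s<d$. With (C2), this gives sub-Gaussian bounds that are uniform in $\chi$.

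So the measures converge as $\chi\uparrow\infty$. The limit is Euclidean invariant and reflection positive, satisfies the growth condition, and has infinite susceptibility. Its spectral density is at most $|k|^{-2s}$, so (8.1) and the Riemann–Lebesgue lemma give mixing.

Finally, $2s<d$ means $\varepsilon<1$. Since $m=0$, the integral in (4.8) is then bounded uniformly over $1\le\chi\le L^d$. So the constant in Corollary 5.4 does not depend on $\chi\ge1$, and (b) holds for the limit. ∎
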